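\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,enumitem}
\usepackage{algorithm,algorithmicx,algpseudocode}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\I{\mathcal{I}}
\def\ri{\mathrm{i}}
\def\ba{\bm{a}}
\def\be{\bm{e}}
\def\bh{\bm{h}}
\def\bq{\bm{q}}
\def\bu{\bm{u}}
\def\bv{\bm{v}}
\def\bw{\bm{w}}
\def\bx{\bm{x}}
\def\by{\bm{y}}
\def\bz{\bm{z}}
\def\BA{\bm{A}}
\def\BB{\bm{B}}
\def\BG{\bm{G}}
\def\BH{\bm{H}}
\def\BI{\bm{I}}
\def\BK{\bm{K}}
\def\BL{\bm{L}}
\def\BQ{\bm{Q}}
\def\BU{\bm{U}}
\def\BY{\bm{Y}}
\def\BZ{\bm{Z}}
\def\BPhi{\bm{\Phi}}
\def\BPsi{\bm{\Psi}}
\def\one{\bm{1}}
\DeclareMathOperator{\tr}{tr}

\title{Explicit systems of phaseless equations with dimension-free stability and nearly optimal sampling complexity}
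\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial time construction of
$m\le n(\log\log n)^{O(\log\log\log\log n)}$
measurement vectors in $\R^n$ or $\C^n$ for which PhaseLift recovers every $\bx$ from $|\BA\bx|^2$. Its error under arbitrary noise obeys the same dimension-free bound as for Gaussian measurements. The result rests on an explicit embedding of $\ell_2^n$ into $\ell_1^N$ with distortion $1+\varepsilon$ and $N/n\le\exp((\log\log\log n)^{1+o(1)})$, which improves Indyk's bound $\exp((\log\log n)^{O(1)})$ exponentially. The main step is a map that shrinks the logarithmic concentration of a vector from $\Delta$ to $\Delta^{1-c}$ at a constant cost in dimension. It is built from orthogonal matrices that spread vectors widely, although their Gram matrix is dominated by a sparse matrix with bounded diagonal.
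\end{abstract}

\section{Introduction}\label{sec:intro}

Consider the recovery of $\bx\in\R^n$ or $\C^n$, up to a global phase, from
\begin{align}
\by=|\BA\bx|^2+\be,\label{eq:problem}
\end{align}
where $\BA$ is a known $m\times n$ matrix and $\be$ is unknown noise. When $\BA$ is Gaussian, a number of equations proportional to $n$ suffices. This was shown for the convex program PhaseLift \cite{CSV} by Cand\`es and Li \cite{CL}, whose error bound holds for all signals and has a constant independent of $n$. The same sampling complexity is attained by Truncated Wirtinger Flow \cite{CC} and by the truncated Riemannian gradient descent of Cai and Wei \cite{CW}. All these guarantees hold with high probability. None of them exhibits a matrix for which it holds.

For explicit matrices much less is known. Reconstruction formulas are available with about $n^2$ measurements \cite{BBCE}. Bodmann and Hammen \cite{BH} and Kech \cite{Kech} designed systems of $O(n)$ equations that can be solved efficiently, but their noise bounds are not uniform in $n$. The polarization method \cite{ABFM} and the approach through spherical designs \cite{GKK} still use randomness in their guarantees for robust or subsampled recovery.

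The obstacle is an old problem in the geometry of normed spaces. An explicit system of $O(n)$ equations with dimension-free stability would give an explicit embedding of $\ell_2^n$ into $\ell_1^{O(n)}$ with bounded distortion; see Section~\ref{sec:result}. Such embeddings exist by the probabilistic arguments of Kashin \cite{Kashin} and Figiel, Lindenstrauss and Milman \cite{FLM}, and $n^{\gamma}$ random bits suffice for any fixed $\gamma>0$ \cite{GLW,IS}. To our knowledge, the best deterministic constructions in the literature are the following two. Indyk \cite{Indyk} obtained bounded distortion in dimension $n\exp((\log\log n)^{O(1)})$. Guruswami, Lee and Razborov \cite{GLR} obtained distortion $(\log n)^{O(\log\log\log n)}$ in dimension $O(n)$. Both proceed in about $\log\log n$ stages, so even a constant loss per stage would cost a power of $\log n$. The number of stages reflects the square-root bottleneck of explicit uncertainty principles. Passing that bottleneck by a fixed exponent, as in \cite{BDFKK,KM}, changes this number only by a constant factor.

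\paragraph{Main contributions}
We reduce the number of stages to $O(\log\log\log n)$. This yields an explicit almost isometric embedding of $\ell_2^n$ into $\ell_1^N$ with
\[
N\le n(\log\log n)^{O(\log\log\log\log n)}.
\]
From it we obtain an explicit system \eqref{eq:problem} of the same size for which PhaseLift satisfies the Gaussian guarantee of \cite{CL}. We do not reach $m=O(n)$. The constants are very large, and the construction is not meant for numerical use.

\paragraph{Outline and notation}
Section~\ref{sec:design} describes the measurements and states the main results. Section~\ref{sec:proofs1} derives them from a spread boosting theorem, which is proved in Section~\ref{sec:proofs2}. Section~\ref{sec:conclusion} lists open problems.

Vectors and matrices are written in bold. We use $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_1$ for the $\ell_1$-norm, and $\|\cdot\|_F$, $\|\cdot\|_*$ for the Frobenius and nuclear norms. The restriction of $\bu$ to an index set $S$ is $\bu_S$, and $[T]=\{1,\dots,T\}$. Logarithms are to base two. Constants in $O(\cdot)$ and $\lesssim$ are absolute. \emph{Explicit} means computable deterministically in polynomial time. We describe the algorithms with exact arithmetic and eigenvalue decompositions; the estimates tolerate inverse polynomial errors, so polynomial precision suffices.

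\section{Measurement design and recovery guarantee}\label{sec:design}

For large $n$ put
\[
\ell=\log\log\log n,\qquad \Lambda(n)=\ell^{C\ell}=(\log\log n)^{C\log\log\log\log n},
\]
where $C$ is a sufficiently large absolute constant.

\subsection{Explicit Euclidean sections}

\begin{theorem}[Explicit Euclidean sections]\label{thm:section}
For every $\varepsilon>0$ and all $n\ge n_0(\varepsilon)$ there is an explicit $\BQ\in\R^{N\times n}$ with $N\le n\Lambda(n)$ and $\BQ^\top\BQ=\BI$ such that
\[
\left|\frac{\|\BQ\bx\|_1}{\sqrt N}-\sqrt{\frac2\pi}\,\|\bx\|\right|\le\varepsilon\|\bx\|,\qquad\forall~\bx\in\R^n.
\]
\end{theorem}

We turn $\BQ$ into phaseless measurements by polarization along an expander, an idea of Alexeev, Bandeira, Fickus and Mixon \cite{ABFM}. The expander is a power of the Margulis--Gabber--Galil graph \cite{GG}. That graph is explicit and $8$-regular, has any prescribed square number of vertices, and its nontrivial eigenvalues are at most $5\sqrt2$ in modulus.

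\begin{algorithm}[ht!]
\caption{Measurement design}\label{alg:design}
\begin{algorithmic}[1]
\State Compute $\BQ$ from Theorem~\ref{thm:section} with $\varepsilon=0.01$ and append zero rows until $N$ is a square. Denote the rows by $\bq_i^\top$.
\State Take a fixed power of the Margulis--Gabber--Galil graph on $[N]$, of degree $D_0$, whose nontrivial eigenvalues are at most $D_0/200$ in modulus. Let $E$ be its multiset of $D_0N$ directed edges.
\State For each $(i,j)\in E$ list $\bq_i$, $\bq_j$, $\bq_i+\bq_j$ and, in the complex case, $\bq_i+\ri\bq_j$.
\State Multiply the $m$ listed vectors by $\sqrt{m/(10D_0)}$ to obtain $\ba_1,\dots,\ba_m$.
\end{algorithmic}
\end{algorithm}

Let $\BA$ have rows $\ba_k^*$, and let $\A(\BH)=(\ba_k^*\BH\ba_k)_{k=1}^m$ for Hermitian $\BH$, so that $\A(\bx\bx^*)=|\BA\bx|^2$. The outer products of the vectors listed for an edge sum to at most $5(\bq_i\bq_i^\top+\bq_j\bq_j^\top)$. Hence
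\begin{align}
\frac1m\sum_{k=1}^m\ba_k\ba_k^*\preceq\BI,\label{eq:normal}
\end{align}
which is the scale of standard Gaussian measurements.

\subsection{Main result: Recovery guarantee of PhaseLift}\label{sec:result}

\begin{theorem}[Main result]\label{thm:main}
For all large $n$, Algorithm~\ref{alg:design} returns $m\lesssim n\Lambda(n)$ vectors such that
\begin{align}
\|\BZ-\bx\bx^*\|_*\lesssim\frac1m\|\A(\BZ-\bx\bx^*)\|_1\le\|\BZ-\bx\bx^*\|_*\label{eq:main}
\end{align}
for all $\bx$ and all $\BZ\succeq0$. Consequently, for every $\bx$ and every $\be$ in \eqref{eq:problem}, any minimizer $\widehat{\BZ}$ of $\|\A(\BZ)-\by\|_1$ over $\BZ\succeq0$ obeys
\[
\|\widehat{\BZ}-\bx\bx^*\|_*\lesssim\frac{\|\be\|_1}{m}.
\]
\end{theorem}

We add two comments.
\begin{itemize}
\item There is no failure probability and no assumption on the signal or the noise. Taking $\BZ=\bz\bz^*$ in \eqref{eq:main} shows that the measurement map is bi-Lipschitz with absolute constants.
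\item Euclidean sections cannot be avoided. In the real case, \eqref{eq:main} gives $\frac1m\sum_k|\ba_k^\top\bu||\ba_k^\top\bv|\gtrsim1$ for all unit $\bu,\bv$. Let $S$ index the $n-1$ largest entries of $\BA\bu$, and choose $\bv$ with $(\BA\bv)_S=0$. By \eqref{eq:normal}, $\sqrt m\lesssim\|(\BA\bu)_{S^c}\|\le\|\BA\bu\|_1/\sqrt n$, while $\|\BA\bu\|_1\le m$. Thus $\BA$ embeds $\ell_2^n$ into $\ell_1^m$ with distortion $O(\sqrt{m/n})$.
\end{itemize}

\section{Proofs of main theorems}\label{sec:proofs1}

For $\bu\in\R^N$ and $\Delta\ge0$ define
\[
\|\bu\|_{[\Delta]}=\max\{\|\bu_S\|:\ |S|\le2^{-\Delta}N\}.
\]
Following \cite{Indyk,GLR}, we make this quantity small for smaller and smaller $\Delta$. A stage in those papers divides $\Delta$ by a constant. The next theorem replaces $\Delta$ by a power of itself.

\begin{theorem}[Spread boosting]\label{thm:boost}
There are absolute constants $c\in(0,1)$ and $C_0$ with the following property. Let $N\ge4$, $0<\eta\le1/2$ and
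\[
(\log\log N+1/\eta)^{C_0}\le\Delta\le2\log N.
\]
Given a subspace $F\subset\R^N$, one can compute deterministically, in time $N^{O(1)}$, a matrix $\BB\in\R^{N'\times N}$ with $N\le N'\lesssim\eta^{-2}N$ and a subspace $F'\subset F$ with $\dim F'\ge\frac12\dim F$ such that
\begin{align}
\big|\|\BB\bu\|^2-\|\bu\|^2\big|&\le\eta\|\bu\|^2,&&\forall~\bu\in F',\label{eq:iso}\\
\|\BB\bu\|_{[\Delta^{1-c}]}&\le\|\bu\|_{[\Delta]}+\eta\|\bu\|,&&\forall~\bu\in\R^N.\label{eq:boost}
\end{align}
\end{theorem}

The proof is deferred to Section~\ref{sec:proofs2}. Iterating the theorem reduces the embedding problem to short blocks.

\begin{lemma}\label{lem:blocks}
For large $n$ there is an explicit linear isometry $\bx\mapsto(\bu^{(1)},\dots,\bu^{(K)})$ from $\R^n$ into $(\R^b)^K$ with $Kb\le n\ell^{O(\ell)}$ and $\log\log n\le\log b\le(\log\log n)^{O(1)}$ such that, uniformly in $\bx$,
\[
(1-o(1))\|\bx\|\le\frac1{\sqrt K}\sum_{j=1}^K\|\bu^{(j)}\|\le\|\bx\|.
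\]
\end{lemma}

\begin{proof}
Let $\eta=\ell^{-2}$ and $\Delta_*=(2\log\log n)^{C_0}$. For a suitable constant $C_1$, at most $C_1\ell$ iterations of $\Delta\mapsto\Delta^{1-c}$ bring $4\log n$ below $\Delta_*$. Start with $N_0=2^{\lceil C_1\ell\rceil}n$, $F_0=\R^{N_0}$ and $\Delta_0=2\log N_0$, so that $\|\cdot\|_{[\Delta_0]}=0$. While $\Delta_j\ge\Delta_*$, apply Theorem~\ref{thm:boost} to $F_j$ and set $F_{j+1}=\BB F_j'$ and $\Delta_{j+1}=\Delta_j^{1-c}$. All ambient dimensions lie between $N_0$ and $n\ell^{O(\ell)}\le n^2$, so the hypotheses hold throughout.

If $\|\bu\|_{[\Delta_j]}\le\epsilon\|\bu\|$ on $F_j$ with $\epsilon\le1$, then the corresponding constant for $F_{j+1}$ is at most $(\epsilon+\eta)/\sqrt{1-\eta}\le\epsilon+3\eta$. We therefore end with a subspace of $\R^N$, $N\le n\ell^{O(\ell)}$, of dimension at least $n$, on which $\|\bu\|_{[\Delta_*]}\lesssim\|\bu\|/\ell$. Embed $\R^n$ isometrically in it, and let $\bu$ be the image of a unit vector.

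Let $t=\lceil\Delta_*^2\rceil$. After padding with zeros to length at most $4N$, identify the coordinates with the walks $(v_1,\dots,v_t)$ in a Margulis--Gabber--Galil graph with vertex set $V$. Take $t$ copies of $\bu/\sqrt t$ and split the $i$-th copy into blocks according to $v_i$. This gives $K=t|V|$ blocks of length $b=8^{t-1}$.

The squared block norms form a probability vector $\mu$. Let $X_i\subset V$ index the blocks of the $i$-th copy on which $\mu>1/K$. The total variation distance of $\mu$ from uniform equals
\[
\sum_{\text{walks}}u_{\text{walk}}^2\cdot\frac1t\sum_{i=1}^t\Big(\one_{X_i}(v_i)-\frac{|X_i|}{|V|}\Big).
\]
By the Chernoff bound for expander walks \cite{Healy}, the inner average exceeds $\epsilon$ for at most a fraction $2e^{-\Omega(\epsilon^2t)}$ of the walks. For $\epsilon=\Delta_*^{-1/4}$ these are fewer than $2^{-\Delta_*}N$ walks. The distance is thus at most $\epsilon+\|\bu\|_{[\Delta_*]}^2=o(1)$. Finally, $1\ge\sum_j\sqrt{\mu_j/K}\ge\sum_j\min\{\mu_j,1/K\}=1-o(1)$.
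\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:section}]
Apply Lemma~\ref{lem:blocks} to $\R^n$, then to each block, and then to each new block. The total dimension remains $n\ell^{O(\ell)}$. The successive block lengths tend to infinity and are at most $\exp(2^{O(\ell)})$, $\exp(\ell^{O(1)})$ and $\exp((\log\ell)^{O(1)})$. The last length is therefore $b=2^{o(\ell)}$. It now suffices to prove the theorem for $\R^b$, with $\varepsilon/2$ in place of $\varepsilon$, in a dimension that is a power of $b$ with exponent depending on $\varepsilon$.

Let $(\epsilon_{ij})_{i\le b,\,j\le\kappa}$ be $\kappa$-wise independent signs on a uniform sample space of size $(b\kappa)^{O(\kappa)}$, and map $\bx$ to $X=\kappa^{-1/2}\sum_{i,j}x_i\epsilon_{ij}$. This is an isometry into $L_2$. As $\kappa\to\infty$, each moment of $X$ tends to the Gaussian moment, uniformly in $b$ and in unit $\bx$. By the method of moments, $\E|X|\to\sqrt{2/\pi}$ uniformly, so a constant $\kappa=\kappa(\varepsilon)$ suffices.
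\end{proof}

We turn to Theorem~\ref{thm:main}. The padded matrix $\BQ$ obeys $\|\BQ\bx\|_1\ge\frac34\sqrt N\|\bx\|$ for real $\bx$. The same holds for complex $\bx$, because $\|\bz\|_1^2\ge\|\operatorname{Re}\bz\|_1^2+\|\operatorname{Im}\bz\|_1^2$. By the Cauchy--Schwarz inequality, every $\bz$ in the range of $\BQ$ then satisfies
\begin{align}
\|\bz_{S^c}\|\ge\tfrac14\|\bz\|\qquad\text{whenever }|S|\le N/4.\label{eq:spread}
\end{align}

\begin{lemma}\label{lem:edges}
Let $\bz,\bw$ be orthonormal vectors in the range of $\BQ$. At least $N/20000$ edges $(i,j)\in E$ satisfy
\[
|z_i|\ge\frac1{4\sqrt N}\qquad\text{and}\qquad|z_iw_j-z_jw_i|\ge\frac{\sqrt{|z_i|^2+|z_j|^2}}{20\sqrt N}.
\]
\end{lemma}

\begin{proof}
Let $I$ index the $\lfloor N/8\rfloor$ largest entries of $\bz$, and put $a=\min_{i\in I}|z_i|$ and $\tau=1/(20\sqrt N)$. By \eqref{eq:spread}, $a\ge1/(4\sqrt N)$. Call an edge \emph{small} if it violates the second inequality. By the expander mixing lemma, at least $N/20000$ edges join any two sets of size at least $N/100$. Suppose the lemma fails. Then any two such sets, the first contained in $I$, are joined by a small edge.

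Put $r_i=w_i/z_i$ for $i\in I$. A small edge inside $I$ has $|r_i-r_j|<\sqrt2\tau/a$. Let the real and imaginary parts of $r$ be medians of those of the $r_i$. Comparing with $\{i\in I:\operatorname{Re}r_i\le\operatorname{Re}r\}$ shows that fewer than $N/100$ indices have $\operatorname{Re}r_j>\operatorname{Re}r+\sqrt2\tau/a$. The same holds in the other three directions. Hence $I'=\{i\in I:|r_i-r|\le2\tau/a\}$ has at least $|I|-N/25\ge N/100$ elements.

All but at most $N/100$ indices $j\notin I$ are thus joined to some $i\in I'$ by a small edge. For these, $|z_j|\le a\le|z_i|$ gives
\[
|w_j-rz_j|\le|w_j-r_iz_j|+|r_i-r||z_j|\le\sqrt2\tau+2\tau<4\tau.
\]
So $\bw-r\bz$ has norm at most $1/5$ outside a set of size at most $N/4$. Since $\|\bw-r\bz\|\ge1$, this contradicts \eqref{eq:spread}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:normal}, $\frac1m\|\A(\BH)\|_1\le\|\BH\|_*$ for every Hermitian $\BH$. For $e=(i,j)\in E$ let $\BQ_e$ have rows $\bq_i^\top$ and $\bq_j^\top$. The measurements listed for $e$ determine the $2\times2$ matrix $\BQ_e\BH\BQ_e^\top$ by polarization, and $\sum_e\BQ_e^\top\BQ_e=2D_0\BI$. Therefore
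\begin{align}
|\tr\BH|\lesssim\sum_{e\in E}\|\BQ_e\BH\BQ_e^\top\|\lesssim\frac1m\|\A(\BH)\|_1.\label{eq:polar}
\end{align}
This proves \eqref{eq:main} for $\bx=0$, so by homogeneity assume $\|\bx\|=1$. Put $\bz=\BQ\bx$, $\BH=\BZ-\bx\bx^*$ and $\epsilon=\frac1m\|\A(\BH)\|_1$. As in \cite{CSV,CL}, we use a dual certificate and split
\[
\BH=\BH_T+\BZ_\perp,\qquad\BH_T=\alpha\bx\bx^*+\bx\bh^*+\bh\bx^*,\qquad\bh\perp\bx,
\]
where $\BZ_\perp\succeq0$ is the compression of $\BZ$ to $\bx^\perp$.

For each edge with $\BQ_e\bx\ne0$ let $\bv_e$ be a unit vector orthogonal to $\BQ_e\bx$, and set $\BY=\sum_e\BQ_e^\top\bv_e\bv_e^*\BQ_e$. Then $\BY\bx=0$. For unit $\bu\perp\bx$ and $\bw=\BQ\bu$, Lemma~\ref{lem:edges} gives
\[
\bu^*\BY\bu=\sum_e\frac{|z_iw_j-z_jw_i|^2}{|z_i|^2+|z_j|^2}\gtrsim1.
\]
Hence $\tr\BZ_\perp\lesssim\langle\BY,\BZ\rangle=\langle\BY,\BH\rangle\lesssim\epsilon$ by \eqref{eq:polar}. It follows that $\frac1m\|\A(\BH_T)\|_1\lesssim\epsilon$, and so $|\alpha|=|\tr\BH_T|\lesssim\epsilon$.

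Now let $\bw=\BQ\bh$. The determinant of $\BQ_e\BH_T\BQ_e^\top$ is $-|z_iw_j-z_jw_i|^2$. By Lemma~\ref{lem:edges} and \eqref{eq:polar},
\[
\|\bh\|\lesssim\sum_{(i,j)\in E}|z_iw_j-z_jw_i|\le\sum_{e\in E}\|\BQ_e\BH_T\BQ_e^\top\|\lesssim\epsilon.
\]
This proves \eqref{eq:main}. The error bound follows because $\|\A(\widehat{\BZ}-\bx\bx^*)\|_1\le2\|\be\|_1$.
\end{proof}

\section{Proofs for Section~\ref{sec:proofs1}}\label{sec:proofs2}

It remains to prove Theorem~\ref{thm:boost}. We first build a very redundant frame $\BPhi$ whose coefficient vectors are well spread. Its columns are grouped into fibers, and $\|\BPhi\bx\|\lesssim\|\bx\|$ whenever $\bx$ has few nonzero entries in each fiber. We then superpose many rearranged copies of $\BPhi^\top$, which removes almost all of the redundancy. Each element of a small set lies in a crowded fiber for at most one copy. Spreading controls that copy, and the norm bound controls the others.

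The norm bound is the difficult part. The matrices that do the spreading have too many significant entries for a termwise estimate. We choose them so that their Gram matrix is dominated, in the semidefinite order, by a matrix with far fewer entries.

\subsection{Tools from the literature}

We use the following results. All objects in them are explicit.
\begin{enumerate}[label=(T\arabic*)]
\item \emph{Linear extractors} (\cite{RRV}; see \cite{CDS} for this form). For $\kappa\le\nu$ and $\epsilon>0$ there is $d_0=O(\log^3(\nu/\epsilon))$ such that, for every $\mu\le\kappa-O(d_0)$, there are $2^{d_0}$ linear maps $\F_2^\nu\to\F_2^\mu$ with the following property. If a distribution has all probabilities at most $2^{-\kappa}$, its images have average total variation distance at most $\epsilon$ from uniform.

\item \emph{Linear lossless condensers} \cite[Theorem~3.3]{GUV}. For positive integers $\nu_0,a,b,\mu$ there are linear maps $\Gamma_y:\F_2^{\nu_0}\to\F_2^{a\mu}$, $y\in\F_{2^a}$, such that $\E_y|\Gamma_y(S)|\ge(1-\nu_0\mu2^{b-a})|S|$ whenever $|S|\le2^{b\mu}$. The map $\Gamma_y$ sends a polynomial $f$ over $\F_{2^a}$ to the values at $y$ of the powers $f^{2^{bi}}$, $0\le i<\mu$, reduced modulo a fixed irreducible polynomial. As observed by Cheraghchi, it is $\F_2$-linear.

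\item \emph{Small-bias sets} \cite{AGHP}. If $d$ is a power of $4$, there are $\xi_1,\dots,\xi_d\in\F_2^e$ on which each nontrivial character has average at most $e/\sqrt d$ in modulus.

\item \emph{A two-distance frame} (see \cite[Sections~3 and 4]{KM}). Let $p\equiv3\pmod4$ be prime and $m_0=(p-1)(p^2+1)$. Join two distinct points of $\F_p^4$ if their difference is a zero of $x_1^2+x_2^2+x_3^2-x_4^2$. There are unit vectors $\bm\phi_a\in\R^{m_0}$, $a\in\F_p^4$, with $\sum_a\bm\phi_a\bm\phi_a^\top=(p^4/m_0)\BI$. For $a\ne b$, $|\langle\bm\phi_a,\bm\phi_b\rangle|$ is at most $2/p$ if $a$ and $b$ are joined, and at most $p^{-2}$ otherwise.

\item \emph{Zahl's incidence theorem} (\cite[Theorem~1.8]{Zahl}, in the form used in \cite{KM}). Let $U\subset\F_p^4$ with $|U|\le p^2$. Either some affine plane conic contains at least $\sqrt{|U|}$ points of $U$, or the joined pairs in $U$ span $O(|U|^{3/2})$ lines.
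\end{enumerate}

\subsection{Sandwiching polynomials and Fourier coefficients}

For a function $f$ on $\{\pm1\}^t$ write $f=\sum_S\hat f(S)\alpha_S$, where $\alpha_S=\prod_{i\in S}\alpha_i$. Expectations are uniform. A \emph{sandwich} for $f$ of degree $D$ and error $\epsilon$ is a pair of real polynomials $P,Z$ of degree at most $D$ with $|f-P|\le Z$ and $\E Z\le\epsilon$; see \cite{Bazzi}. We say that $f$ has \emph{cost} $(k,s)$ if it has a sandwich of degree $k+sl$ and error $4^{-l}$ for every integer $l\ge1$. The first lemma is a variant of the XOR lemma for sandwiches in \cite{GMRTV}.

\begin{lemma}\label{lem:product}
A product of $j$ sign-valued functions of cost $(k,s)$ on disjoint sets of variables has, for every integer $l\ge0$, a sandwich of degree $jk+sl$ and error $2^{3j-l}$.
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. Let $(Q_l,Y_l)$ be the sandwiches for the product of the first $j-1$ factors. Let $(P_i,Z_i)$ be those for the last factor $f$, with $P_0=0$ and $Z_0=1$. Since $f=(f-P_l)+\sum_{i=1}^l(P_i-P_{i-1})$, the pair
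\[
\sum_{i=1}^l(P_i-P_{i-1})Q_{l-i},\qquad Z_l+\sum_{i=1}^l(Z_i+Z_{i-1})Y_{l-i}
\]
is a sandwich of the stated degree for the whole product. By independence, its error is at most $4^{-l}+\sum_{i\ge1}5\cdot4^{-i}2^{3(j-1)-l+i}\le2^{3j-l}$.
\end{proof}

Fix $M=10^6+1$. For $\alpha\in\{\pm1\}^M$ let $X=\sum_i\alpha_i$, which is odd, and set
\begin{align}
g_1(\alpha)=\sqrt2\sin(\pi X/4)=2^{-(M-1)/2}\sum_{|S|\text{ odd}}\pm\alpha_S\in\{\pm1\}.\label{eq:g1}
\end{align}
The expansion follows from $e^{\ri\pi X/4}=2^{-M/2}\prod_i(1+\ri\alpha_i)$. The Fourier mass of $g_1$ sits near degree $M/2$, yet $g_1$ can be sandwiched at a smaller degree. Sandwiches for tests modulo an integer are closely related to the questions studied in \cite{BHLV}; here we need a specific constant.

\begin{lemma}\label{lem:base}
The function $g_1$ has a sandwich of degree $0.41M$ and error $4^{-M/1000}$.
\end{lemma}

\begin{proof}
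The polynomials $p_i=\binom Mi^{-1/2}\sum_{|S|=i}\alpha_S$ are orthonormal and satisfy $Xp_i=a_{i+1}p_{i+1}+a_ip_{i-1}$, where $a_i=\sqrt{i(M-i+1)}\le M$. Write $e^{\ri sX}=\sum_i\gamma_i(s)p_i$. Then
\[
|\gamma_i(s)|^2=\binom Mi\sin^{2i}s\,\cos^{2(M-i)}s,\qquad\gamma_i'=\ri(a_i\gamma_{i-1}+a_{i+1}\gamma_{i+1}).
\]
Let $j=\lceil M/5\rceil$. For $0\le s\le\pi/8$ we have $\sin^2s<0.15$, so Hoeffding's inequality gives $|\gamma_j|,|\gamma_{j+1}|\le e^{-M/400}$. The truncation $V_s=\sum_{i\le j}\gamma_i(s)p_i$ satisfies $V_0=1$ and
\[
\partial_sV_s-\ri XV_s=\ri a_{j+1}(\gamma_{j+1}p_j-\gamma_jp_{j+1}).
\]
Put $V=V_{\pi/8}$ and $\zeta=Me^{-M/400}$. Integrating the derivative of $e^{-\ri sX}V_s$ gives $|e^{\ri\pi X/8}-V|\le\zeta(|p_j|+|p_{j+1}|)$ at every point. Hence
\[
|e^{\ri\pi X/4}-V^2|\le2\zeta+(\zeta+2\zeta^2)(p_j^2+p_{j+1}^2).
\]
Take $P=\sqrt2\operatorname{Im}(V^2)$ and let $Z$ be $\sqrt2$ times the right hand side. The degree is at most $2j+2\le0.41M$, and $\E Z\le12\zeta\le4^{-M/1000}$.
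\end{proof}

Composition enlarges this gap. Let $g_0$ be a single variable, and let $g_r$ be $g_1$ applied to $M$ copies of $g_{r-1}$ on disjoint variables. Each $g_r$ is an odd sign-valued function of $M^r$ variables, so it has mean zero. Put
\[
k_r=(0.45M)^r,\qquad h_r=(0.5M)^r.
\]

\begin{lemma}\label{lem:compose}
The function $g_r$ has cost $(k_r,k_r/200)$. For $r\ge1$, the values $\hat g_r(S)^2$ that exceed $2^{-h_r}$ sum to at most $1/2$.
\end{lemma}

\begin{proof}
The cost bound is clear for $r=0$. Let $r,l\ge1$. The function $g_1$ has a sandwich $(P,Z)$ of degree $0.41M+2000l$ and error $4^{-l-1}$: use Lemma~\ref{lem:base} if $l+1\le M/1000$, and $(g_1,0)$ otherwise. Note that $|\hat P(S)|\le2$ and $|\hat Z(S)|\le1$.

Substitute the copies of $g_{r-1}$ into $P$ and $Z$. They are independent uniform signs, so $\E Z$ is unchanged. For each monomial $S$ that occurs, let $(Q_S,Y_S)$ be the sandwich of Lemma~\ref{lem:product} for the corresponding product of copies, with parameter $l'=4M+2l+3$. Then
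\[
\sum_S\hat P(S)Q_S,\qquad\sum_S\hat Z(S)Q_S+\sum_S\big(|\hat P(S)|+|\hat Z(S)|\big)Y_S
\]
is a sandwich for $g_r$. Its error is at most $4^{-l-1}+4\cdot2^M2^{3M-l'}\le4^{-l}$. Its degree is at most
\[
k_{r-1}(0.41M+2000l+l'/200)\le k_{r-1}(0.45M+2250l)\le k_r+k_rl/200.
\]

For the second claim, view $g_r$ as an $M$-ary tree of depth $r$. By \eqref{eq:g1} and $\E g_{r-1}=0$, the distribution $\hat g_r(S)^2$ is generated as follows. Select the root, let every selected internal node select a uniformly random odd subset of its children, and let $S$ be the set of selected leaves. The set $S$ determines all the choices. If $Y$ nodes are selected at depth $r-1$, then $\hat g_r(S)^2\le2^{-(M-1)Y}$.

The number of selected children of a node has mean $M/2$ and variance $M/4$. The variance formula for branching processes gives $\E Y=(M/2)^{r-1}$ and $\operatorname{Var}Y\le(\E Y)^2/(M-2)$. With probability at least $1/2$ we thus have $Y\ge\frac34\E Y$, and then $(M-1)Y\ge h_r$.
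\end{proof}

\subsection{Spreading matrices with a sparse majorant}

From now on,
\[
\beta=\frac{\log(10/9)}{8\log M},\qquad c=\frac\beta4,\qquad w=\lceil\Delta^{1-2c}\rceil,\qquad R=2^w.
\]
Let $V=\F_2^\nu$, $W=\F_2^w$ and $\I=[R]\times V\times W$. The \emph{color} of $(\sigma,v,z)\in\I$ is $(\sigma,z)$. Matrices indexed by $V\times W$ act coordinatewise on functions $f$ from $V\times W$ to a Euclidean space. We write $|f|(v)=(\sum_z\|f(v,z)\|^2)^{1/2}$. For $X\subset V$, $\one_Xf$ is the restriction of $f$ to $X\times W$.

\begin{lemma}\label{lem:family}
Let $\Delta$ be sufficiently large and $(\log\nu)^{4/\beta}\le\Delta\le3\nu$. In time $2^{O(\nu)}$ one can compute orthogonal matrices $\BU_1,\dots,\BU_R$, indexed by $V\times W$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\|f\|\le1$, $|f|^2\le2^{\Delta+1}/|V|$ everywhere and $|X|\le2^{-2w}|V|$, then $\frac1R\sum_\sigma\|\one_X\BU_\sigma f\|^2\le\Delta^{-2}$.
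\item The block matrix $\BG=(\BU_\sigma\BU_{\sigma'}^\top)_{\sigma,\sigma'}$ obeys $\BG\preceq\BL$ for a symmetric matrix $\BL$ indexed by $\I$. The diagonal entries of $\BL$ are at most $2$, its absolute row sums are at most $2^{2w}$, and its entries between distinct indices of the same color vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be the largest integer with $M^r\le\sqrt\Delta$, and let $l_0=\lceil8\log\Delta\rceil$. Let $g$ be the product of $l_0$ copies of $g_r$ on $t=l_0M^r$ distinct variables. A squared coefficient of $g$ exceeds $2^{-h_r}$ only if all its $l_0$ factors do. By Lemma~\ref{lem:compose},
\begin{align}
\sum_{S:\ \hat g(S)^2>2^{-h_r}}\hat g(S)^2\le\Delta^{-8}.\label{eq:entropy}
\end{align}
Put $\nu_0=\min\{\nu,\lceil2\Delta\rceil\}$ and $J=\lceil\nu_0/h_r\rceil$. Since $k_r/h_r=0.9^r\lesssim\Delta^{-4\beta}$,
\begin{align}
Jk_r\lesssim\Delta^{1-4\beta}.\label{eq:gain}
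\end{align}

\paragraph{Construction}
We first choose $2^{d_0}$ subspaces $K_s\subset V$ of dimension $\nu_0$, with $d_0\lesssim\Delta^\beta$. If $\nu_0=\nu$, take only $V$. Otherwise take the kernels of the maps in (T1) with $\kappa=\lfloor\nu-\Delta-1\rfloor$, $\epsilon=\Delta^{-8}$ and output length $\nu-\nu_0$. A map that is not onto produces distance at least $1/2$, so at most a fraction $2\epsilon$ of the maps are not onto. We replace them by arbitrary surjections, which raises the error to at most $3\epsilon$.

Identify each $K_s$ with $\F_2^{\nu_0}$ and apply (T2) with
\[
b=\lceil\Delta^\beta\rceil,\qquad a=b+\lceil10\log\Delta\rceil,\qquad\mu=\lfloor(\nu_0-t)/a\rfloor.
\]
The relative loss in (T2) is $O(\Delta^{-8})$, each $\Gamma_y$ has a kernel of dimension at least $t$ in $K_s$, and
\begin{align}
\nu_0-b\mu\le t+a+(a-b)\mu\lesssim\Delta^{1-\beta}\log\Delta.\label{eq:slack}
\end{align}

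Consider the labels $\iota=(s,j,y,i)$ with $j\in[J]$, $y\in\F_{2^a}$ and $i\in[t]$. Their number is less than $2^{e_0}$ for an integer $e_0\lesssim\Delta^\beta$. For each $(s,j,y)$ choose $t$ linearly independent vectors $v_{s,j,y,i}$ in the kernel of $\Gamma_y$ in $K_s$. Put
\[
R_0=2^{d_0+aJ},\qquad D=\lceil k_r(8Jl_0+\log R_0)\rceil.
\]
By \eqref{eq:gain}, $\log R_0\le D\lesssim\Delta^{1-3\beta}$, and hence $De_0=o(w)$. Assign distinct nonzero elements $\omega_\iota\in\F_{2^{e_0}}$ to the labels, and regard $z_\iota=(\omega_\iota,\omega_\iota^2,\dots,\omega_\iota^D)$ as an element of $W$. By the Vandermonde determinant, no nonempty set of at most $D$ of the $z_\iota$ sums to zero.

Let $\bm\alpha_\iota$ be the matrix of translation by $(v_\iota,z_\iota)$ on $V\times W$. These matrices are commuting symmetric involutions, so a sign-valued function of them is a symmetric orthogonal matrix. For each of the $R_0$ tuples $\sigma=(s,y_1,\dots,y_J)$ define
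\[
\BU_\sigma=\prod_{j=1}^J\BU_{s,j,y_j},\qquad\BU_{s,j,y}=g(\bm\alpha_{s,j,y,1},\dots,\bm\alpha_{s,j,y,t}).
\]
Finally, repeat each $\BU_\sigma$ exactly $R/R_0$ times.

\paragraph{Proof of (i)}
Choose $\sigma$ uniformly. The function $|f|^2$ is dominated by a probability distribution with all probabilities at most $2^{\Delta+1-\nu}$. Let $f_0$ be obtained by setting $f$ to zero on the cosets of $K_s$ on which $|f|^2$ sums to more than $\theta_0^2:=2^{1+\nu_0-\nu}$. This threshold is twice the uniform probability of a coset, so $\E\|f-f_0\|^2\lesssim\Delta^{-8}$. Define
\[
\theta_*=2^{-b\mu/2}\theta_0,\qquad\theta_j=2^{-h_r/2}\theta_{j-1}+2^{t/2}\theta_*.
\]
Let $f_j$ be the nearest function to $\BU_{s,j,y_j}f_{j-1}$ with $|f_j|\le\theta_j$; it is obtained by scaling down at each $v$. Neither operation increases the squared norm on a coset of $K_s$. Thus $\|f_j\|\le1$, and $|f_j|^2$ sums to at most $\theta_0^2$ on each coset. We claim that
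\begin{align}
\E\|\BU_{s,j,y_j}f_{j-1}-f_j\|^2\lesssim\Delta^{-8}.\label{eq:round}
\end{align}

Condition on $s,y_1,\dots,y_{j-1}$ and write $y=y_j$. Call $v$ \emph{large} if $|f_{j-1}|(v)>\theta_*$. Each coset of $K_s$ contains at most $2^{b\mu}$ large points. In each coset of $\ker\Gamma_y$ that contains a large point, keep one where $|f_{j-1}|$ is maximal. Split $f_{j-1}=f'+f''+f'''$ according to the kept points, the other large points, and the remaining points.

For a fixed coset of $K_s$, translated to $K_s$, let $S_\lambda$ be its set of large points with $|f_{j-1}|^2>\lambda$. The coset contributes $\int_0^\infty(|S_\lambda|-|\Gamma_y(S_\lambda)|)\,d\lambda$ to $\|f''\|^2$. By (T2), $\E_y\|f''\|^2\lesssim\Delta^{-8}$.

The matrix $\BU_{s,j,y}$ preserves the squared norm on each coset of the span of the $v_{s,j,y,i}$. These cosets have size $2^t$, so $|\BU_{s,j,y}f'''|\le2^{t/2}\theta_*$.

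The points $v+\sum_{i\in S}v_{s,j,y,i}$, with $v$ kept and $S\subset[t]$, are all distinct. At such a point $|\BU_{s,j,y}f'|$ equals $|\hat g(S)|\,|f'|(v)$, and elsewhere it vanishes. By \eqref{eq:entropy}, it is at most $2^{-h_r/2}\theta_{j-1}$ after removing a part of squared norm at most $\Delta^{-8}$. The three estimates together prove \eqref{eq:round}.

Summing the errors gives $(\E\|\BU_\sigma f-f_J\|^2)^{1/2}\lesssim J\Delta^{-4}\lesssim\Delta^{-3}$. Since $Jh_r\ge b\mu$, we have $\theta_J\le3\cdot2^{t/2}\theta_*$, and \eqref{eq:slack} gives $\theta_J^2\le2^w/|V|$. Hence $\|\one_Xf_J\|^2\le2^{-w}$, and (i) follows.

\paragraph{Proof of (ii)}
Consider first the $R_0$ matrices before repetition. Since $g^2=1$, common factors cancel in $\BU_\sigma\BU_{\sigma'}^\top$. What remains is a product of at most $2Jl_0$ copies of $g_r$ on disjoint sets of labels. Apply Lemmas~\ref{lem:product} and \ref{lem:compose} with $l=6Jl_0+\log R_0$. As a function of formal signs $\alpha_\iota$, this product has a sandwich $(P_{\sigma\sigma'},Z_{\sigma\sigma'})$ of degree $D$ and error $1/R_0$. Choose it symmetrically in $\sigma,\sigma'$, and define the blocks
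\[
\BL_{\sigma\sigma'}=P_{\sigma\sigma'}(\bm\alpha)\quad(\sigma\ne\sigma'),\qquad\BL_{\sigma\sigma}=\BI+\sum_{\sigma'\ne\sigma}Z_{\sigma\sigma'}(\bm\alpha).
\]
In a common eigenbasis of the $\bm\alpha_\iota$, the matrix $\BL-\BG$ splits into symmetric $R_0\times R_0$ matrices that are diagonally dominant with nonnegative diagonal. Thus $\BG\preceq\BL$.

A nonconstant multilinear monomial of degree at most $D$ is a translation that changes the $W$-coordinate. Only constant terms therefore contribute between indices of the same color. They give diagonal entries $1+\sum_{\sigma'}\E Z_{\sigma\sigma'}\le2$ and nothing else. Each polynomial has at most $2^{De_0}$ coefficients, all at most $2$ in modulus. The absolute row sums are thus $O(R_02^{De_0})$, which is at most $2^w$. Repetition tensors both $\BG$ and $\BL$ with an all-ones matrix of size at most $2^w$, and the copies receive different colors. This proves (ii).
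\end{proof}

\subsection{Mutually incoherent dictionaries}

We will attach a dictionary to each color. The dictionaries must be nearly tight, and incoherent for sparsity above the square root of their size. The frame and the incidence argument below are those of K\"ummerle and Mixon \cite{KM}. We select the columns differently in order to get tightness.

\begin{lemma}\label{lem:inner}
Let $p\equiv3\pmod4$ be a large prime and $m_0$ as in {\rm(T4)}. Put
\[
\rho=\lceil p^{1/50}\rceil,\qquad\lambda=\rho p^3/m_0,\qquad k=p^{9/5},\qquad\delta=p^{-1/200},
\]
and let $d$ be the least power of $4$ with $d\ge2\lambda m_0$. In time $p^{O(1)}$ one can compute matrices $\BPsi_\chi\in\R^{m_0\times d}$, $1\le\chi\le\sqrt p$, with columns of norm at most one, such that $\|\BPsi_\chi\BPsi_\chi^\top-\lambda\BI\|\le\delta\lambda$ and
\[
\|\BPsi_\chi\bx\|^2\le2\|\bx\|^2,\qquad|\langle\BPsi_\chi\bx,\BPsi_{\chi'}\bx'\rangle|\le\delta\|\bx\|\|\bx'\|\quad(\chi\ne\chi')
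\]
whenever $\bx$ and $\bx'$ each have at most $k$ nonzero entries.
\end{lemma}

\begin{proof}
Let $\kappa=10^4$, and let $\pi:\F_p^4\cong\F_{p^4}\to\F_p$ be the trace of a random polynomial of degree less than $\kappa$. Its values are uniform and $\kappa$-wise independent. Let the sets $Y_\chi$ be the preimages of fixed disjoint $\rho$-element subsets of $\F_p$.

The matrix $\bm E_\chi=\sum_{a\in Y_\chi}\bm\phi_a\bm\phi_a^\top-\lambda\BI$ has mean zero, and $\E\tr\bm E_\chi^\kappa$ is the same as under full independence. In that case the matrix Bernstein inequality \cite{Tropp} gives $\mathbb P(\|\bm E_\chi\|\ge u)\le2m_0e^{-u^2/(2\lambda+u)}$. Hence $\E\tr\bm E_\chi^\kappa\lesssim p^3(\sqrt\rho\log p)^\kappa$. By Markov's inequality, $\|\bm E_\chi\|>\delta\lambda$ has probability $O(p^{-40})$.

There are $O(p^{18})$ lines and plane conics, each with at most $2p$ points. By the $\kappa$-th moment bound, a given one contains more than $3\rho$ points of $Y_\chi$ with probability $O(\rho^{-\kappa/2})=O(p^{-100})$. Some $\pi$ therefore avoids all these events, and we find it by trying all $p^{4\kappa}$ polynomials. Taking traces gives $|Y_\chi|\le d$. Let $\BPsi_\chi$ have columns $\bm\phi_a$, $a\in Y_\chi$, padded with zero columns.

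Let $U\subset Y_\chi\cup Y_{\chi'}$ with $|U|\le2k$, and let $\bm J$ be its adjacency matrix. Lines and conics contain at most $6\rho$ points of $U$. Every subset $U'\subset U$ thus contains $O(\rho^2|U'|^{3/2})$ joined pairs: this follows from (T5) if $\sqrt{|U'|}>6\rho$, and is trivial otherwise. For $I,I'\subset U$ with $1\le|I|\le|I'|$, splitting $I'$ into pieces of size at most $|I|$ gives
\[
\one_I^\top\bm J\one_{I'}\lesssim\rho^2|I'|\sqrt{|I|}\lesssim\rho^2\sqrt k\sqrt{|I||I'|}.
\]
A nonnegative unit vector with entries $x_1\ge x_2\ge\cdots$ is a nonnegative combination of normalized indicators of total weight $\sum_ix_i(\sqrt i-\sqrt{i-1})\lesssim\sqrt{\log p}$. Hence $\|\bm J\|\lesssim\rho^2\sqrt k\log p$. By (T4), the Gram matrix of $(\bm\phi_a)_{a\in U}$ differs from $\BI$ in norm by at most $2\|\bm J\|/p+2k/p^2=O(p^{-0.06}\log p)$. This is less than $\delta$, which gives both remaining bounds.
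\end{proof}

\subsection{Proof of Theorem~\ref{thm:boost}}

Taking $C_0$ large ensures that $\Delta$ exceeds any required constant, that $\Delta\ge10/\eta$, and that $w\ge\log\log N$. Choose a prime $p\equiv3\pmod4$ in $[2^{400w},2^{400w+1}]$ and use the notation of Lemma~\ref{lem:inner}. Then $\delta\le2^{-2w}$, and there is a separate dictionary for each of the $2^{2w}$ colors. Put
\[
T=\lfloor\eta^2R\lambda/32\rfloor,\qquad\text{so that}\quad1\le T\le p^{1/40}.
\]
Choose $\nu$ with $N\le T|V||W|m_0<2N$. Then $\log N-O(w)\le\nu\le\log N$, so Lemma~\ref{lem:family} applies. After padding with zeros, write $\bu\in\R^N$ as $(\bu_1,\dots,\bu_T)$ with $\bu_\tau:V\times W\to\R^{m_0}$. The output coordinates are $\Omega=\I\times[d]$. Since $2\lambda m_0\le d\le8\lambda m_0$, their number $N'$ obeys $N\le N'\lesssim\eta^{-2}N$.

\paragraph{The frame}
For $\bx=(\bx_a)_{a\in\I}$ with $\bx_a\in\R^d$, let $\bw_a=\BPsi_{\chi(a)}\bx_a$, where $\chi(a)$ is the color of $a$. Group these vectors into functions $\bw_\sigma:V\times W\to\R^{m_0}$, and define $\BPhi\bx=\sum_\sigma\BU_\sigma^\top\bw_\sigma$. The columns of $\BPhi$ have norm at most one, and
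\begin{align}
\|\BPhi\BPhi^\top-R\lambda\BI\|\le\delta R\lambda,\qquad(\BPhi^\top f)_{(\sigma,v,z)}=\BPsi_{(\sigma,z)}^\top(\BU_\sigma f)(v,z).\label{eq:tight}
\end{align}
If every $\bx_a$ has at most $k$ nonzero entries, Lemma~\ref{lem:family}(ii) and Lemma~\ref{lem:inner} give
\begin{align}
\|\BPhi\bx\|^2=\sum_{a,b}G_{ab}\langle\bw_a,\bw_b\rangle\le\sum_{a,b}L_{ab}\langle\bw_a,\bw_b\rangle\le(4+2^{2w}\delta)\|\bx\|^2\le5\|\bx\|^2.\label{eq:light}
\end{align}

\paragraph{Superposition}
Identify $\I$ with the field $\F_{2^e}$, where $e=\nu+2w\le p^{1/100}$. Choose distinct $\mu_1,\dots,\mu_T\in\F_{2^e}$, and take $\xi_1,\dots,\xi_d$ from (T3). The \emph{$\tau$-fiber} of $(a,i)\in\Omega$ is $a+\mu_\tau\xi_i\in\I$. Let the column of $\BPhi_\tau$ at $\omega=(a,i)$ be the column of $\BPhi$ at $(a+\mu_\tau\xi_i,i)$, multiplied by a sign $\epsilon_{\tau\omega}$ to be chosen below. Define
\[
\BB\bu=\frac1{\sqrt{R\lambda}}\sum_{\tau=1}^T\BPhi_\tau^\top\bu_\tau.
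\]

\paragraph{Proof of \eqref{eq:iso}}
By \eqref{eq:tight}, the terms $\tau=\tau'$ in the expansion of $\|\BB\bu\|^2$ sum to within $\delta\|\bu\|^2$ of $\|\bu\|^2$. Place the unsigned column $\omega$ of $\BPhi_\tau$ in the $\tau$-th input block, and let $\bm\psi_{\tau\omega}$ be its projection onto $F$. On $F$, the other terms form the quadratic form of
\[
\BK=\frac1{R\lambda}\sum_\omega\sum_{\tau<\tau'}\epsilon_{\tau\omega}\epsilon_{\tau'\omega}\big(\bm\psi_{\tau\omega}\bm\psi_{\tau'\omega}^\top+\bm\psi_{\tau'\omega}\bm\psi_{\tau\omega}^\top\big).
\]
We have $\|\bm\psi_{\tau\omega}\|\le1$, and $\sum_{\tau,\omega}\|\bm\psi_{\tau\omega}\|^2\le2R\lambda\dim F$ by \eqref{eq:tight}. For independent uniform signs,
\[
\E\|\BK\|_F^2\le\frac4{(R\lambda)^2}\sum_\omega\sum_{\tau<\tau'}\|\bm\psi_{\tau\omega}\|^2\|\bm\psi_{\tau'\omega}\|^2\le\frac{4T}{R\lambda}\dim F\le\frac{\eta^2}8\dim F.
\]
Since $\|\BK\|_F^2$ is a polynomial of degree four in the signs, the method of conditional expectations finds signs attaining this bound in polynomial time. At most half of the eigenvalues of $\BK$ on $F$ then exceed $\eta/2$ in modulus. Let $F'$ be spanned by the remaining eigenvectors. As $\delta\le\eta/2$, \eqref{eq:iso} follows.

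\paragraph{Crowded fibers}
Let $S\subset\Omega$ with $|S|\le2^{-\Delta^{1-c}}N'$. Since $N'=2^{O(w)}|V|$ and $w=o(\Delta^{1-c})$, we have $|S|\le2^{-2w}|V|$. We claim that there are disjoint sets $S_1,\dots,S_T\subset S$ such that $S\setminus S_\tau$ has at most $k$ elements in each $\tau$-fiber.

Let $S'\subset S$ be nonempty, and let $H_\tau\subset\I$ be the set of $\tau$-fibers containing more than $k$ elements of $S'$. Then $|H_\tau|\le|S'|/k$. For $\tau\ne\tau'$, the elements $(\mu_\tau+\mu_{\tau'})\xi_i$ also have bias at most $e/\sqrt d$. Apply the expander mixing lemma to the Cayley graph they generate. The number of elements of $\Omega$ with $\tau$-fiber in $H_\tau$ and $\tau'$-fiber in $H_{\tau'}$ is at most
\[
\frac{d|H_\tau||H_{\tau'}|}{|\I|}+e\sqrt{d|H_\tau||H_{\tau'}|}\le\Big(\frac d{k^2}+\frac{e\sqrt d}k\Big)|S'|\le p^{-1/4}|S'|.
\]
There are fewer than $p^{1/20}$ pairs $\tau,\tau'$. Hence some element of $S'$ has its $\tau$-fiber in $H_\tau$ for at most one $\tau$.

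Start with $S'=S$. Remove such an element, put it in $S_\tau$ if there is such a $\tau$, and repeat with the sets $H_\tau$ recomputed. Consider the elements of $S\setminus S_\tau$ in one $\tau$-fiber. When the first of them was removed, all of them were present and the fiber was not in $H_\tau$. So there are at most $k$ of them, which proves the claim.

\paragraph{Proof of \eqref{eq:boost}}
Let $\|\bu\|=1$, and let $\by$ be a unit vector supported on $S$. By \eqref{eq:light}, $\|\BPhi_\tau\by_{S\setminus S_\tau}\|\le\sqrt5$. Split $\by=\by_{S\setminus S_\tau}+\by_{S_\tau}$ in the $\tau$-th term of $\langle\by,\BB\bu\rangle$. Since the $S_\tau$ are disjoint, the Cauchy--Schwarz inequality gives
\begin{align}
\langle\by,\BB\bu\rangle\le\sqrt{\frac{5T}{R\lambda}}+\Big(\frac1{R\lambda}\sum_\tau\|(\BPhi_\tau^\top\bu_\tau)_{S_\tau}\|^2\Big)^{1/2}.\label{eq:split}
\end{align}
The first term is at most $0.4\eta$. Let $X_\tau\subset V$ consist of the $V$-coordinates of the $\tau$-fibers of the elements of $S_\tau$, so that $|X_\tau|\le2^{-2w}|V|$. By \eqref{eq:tight}, the second term is at most $\sqrt{1+\delta}\,\mathcal N(\bu)$, where the seminorm $\mathcal N$ is defined by
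\[
\mathcal N(\bu)^2=\sum_\tau\frac1R\sum_\sigma\|\one_{X_\tau}\BU_\sigma\bu_\tau\|^2\le\|\bu\|^2.
\]

Write $\bu=\bu'+\bu''$, where $\bu'$ keeps the $\lfloor2^{-\Delta}N\rfloor$ largest entries. Then $\mathcal N(\bu')\le\|\bu\|_{[\Delta]}$. The squared entries of $\bu''$ are at most $2^\Delta/N$, so $|\bu_\tau''|^2\le2^{\Delta+1}/(T|V|)$. Apply Lemma~\ref{lem:family}(i) to $\bu_\tau''$ divided by $(\|\bu_\tau''\|^2+1/T)^{1/2}$, and sum over $\tau$. This gives $\mathcal N(\bu'')^2\le2\Delta^{-2}$. Substituting into \eqref{eq:split},
\[
\langle\by,\BB\bu\rangle\le0.4\eta+\sqrt{1+\delta}\Big(\|\bu\|_{[\Delta]}+\frac{\sqrt2}\Delta\Big)\le\|\bu\|_{[\Delta]}+\eta.
\]
Maximizing over $S$ and $\by$ proves \eqref{eq:boost}. Every step takes time polynomial in $N$, since $|V|$, $R$ and $p$ are at most $N$. This completes the proof.\qed

\section{Conclusion and future directions}\label{sec:conclusion}

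The Gaussian recovery guarantee for PhaseLift can be met by an explicit system whose size exceeds the optimum by a factor $\exp((\log\log\log n)^{1+o(1)})$. The same factor suffices for explicit almost Euclidean sections of $\ell_1$. Three questions remain open.
\begin{itemize}
\item Can the factor be removed? It comes from the $O(\log\log\log n)$ uses of Theorem~\ref{thm:boost}. A bounded number of stages would call for a much larger gap than the polynomial one in Lemma~\ref{lem:compose}, or for another way to prove \eqref{eq:light}.
\item We have analyzed a convex decoder. It would be interesting to know whether the Riemannian iteration of \cite{CW}, suitably truncated and initialized, converges at a dimension-free rate on an explicit system of comparable size.
\item Our constants and the exponent of the running time are far from practical. A construction with moderate constants and a fast matrix-vector product is desirable.
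\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{ABFM} B.~Alexeev, A.~S. Bandeira, M.~Fickus, and D.~G. Mixon. Phase retrieval with polarization. \emph{SIAM J. Imaging Sci.}, 7, 2014.
\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures Algorithms}, 3, 1992.
\bibitem{BBCE} R.~Balan, B.~G. Bodmann, P.~G. Casazza, and D.~Edidin. Painless reconstruction from magnitudes of frame coefficients. \emph{J. Fourier Anal. Appl.}, 15, 2009.
\bibitem{Bazzi} L.~Bazzi. Polylogarithmic independence can fool DNF formulas. \emph{SIAM J. Comput.}, 38, 2009.
\bibitem{BH} B.~G. Bodmann and N.~Hammen. Algorithms and error bounds for noisy phase retrieval with low-redundancy frames. arXiv:1412.6678.
\bibitem{BHLV} R.~Boppana, J.~H{\aa}stad, C.~H. Lee, and E.~Viola. Bounded independence vs.\ moduli. In \emph{RANDOM}, 2016.
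\bibitem{BDFKK} J.~Bourgain, S.~Dilworth, K.~Ford, S.~Konyagin, and D.~Kutzarova. Explicit constructions of RIP matrices and related problems. \emph{Duke Math. J.}, 159, 2011.
\bibitem{CW} J.-F. Cai and K.~Wei. Solving systems of phaseless equations via Riemannian optimization with optimal sampling complexity. arXiv:1809.02773.
\bibitem{CL} E.~J. Cand\`es and X.~Li. Solving quadratic equations via PhaseLift when there are about as many equations as unknowns. \emph{Found. Comput. Math.}, 14, 2014.
\bibitem{CSV} E.~J. Cand\`es, T.~Strohmer, and V.~Voroninski. PhaseLift: exact and stable signal recovery from magnitude measurements via convex programming. \emph{Comm. Pure Appl. Math.}, 66, 2013.
\bibitem{CC} Y.~Chen and E.~J. Cand\`es. Solving random quadratic systems of equations is nearly as easy as solving linear systems. \emph{Comm. Pure Appl. Math.}, 70, 2017.
\bibitem{CDS} M.~Cheraghchi, F.~Didier, and A.~Shokrollahi. Invertible extractors and wiretap protocols. \emph{IEEE Trans. Inform. Theory}, 58, 2012.
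\bibitem{FLM} T.~Figiel, J.~Lindenstrauss, and V.~D. Milman. The dimension of almost spherical sections of convex bodies. \emph{Acta Math.}, 139, 1977.
\bibitem{GG} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. \emph{J. Comput. System Sci.}, 22, 1981. See also S.~Hoory, N.~Linial, and A.~Wigderson, Expander graphs and their applications, \emph{Bull. Amer. Math. Soc.}, 43, 2006, Section~8.
\bibitem{GMRTV} P.~Gopalan, R.~Meka, O.~Reingold, L.~Trevisan, and S.~Vadhan. Better pseudorandom generators from milder pseudorandom restrictions. In \emph{FOCS}, 2012.
\bibitem{GKK} D.~Gross, F.~Krahmer, and R.~Kueng. A partial derandomization of PhaseLift using spherical designs. arXiv:1310.2267.
\bibitem{GLR} V.~Guruswami, J.~R. Lee, and A.~Razborov. Almost Euclidean subspaces of $\ell_1^N$ via expander codes. \emph{Combinatorica}, 30, 2010.
\bibitem{GLW} V.~Guruswami, J.~R. Lee, and A.~Wigderson. Euclidean sections of $\ell_1^N$ with sublinear randomness and error-correction over the reals. In \emph{RANDOM}, 2008.
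\bibitem{GUV} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56, 2009.
\bibitem{Healy} A.~Healy. Randomness-efficient sampling within NC$^1$. \emph{Comput. Complexity}, 17, 2008.
\bibitem{Indyk} P.~Indyk. Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$. In \emph{STOC}, 2007.
\bibitem{IS} P.~Indyk and S.~Szarek. Almost-Euclidean subspaces of $\ell_1^N$ via tensor products: a simple approach to randomness reduction. In \emph{RANDOM}, 2010.
\bibitem{Kashin} B.~S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 41, 1977.
\bibitem{Kech} M.~Kech. Explicit frames for deterministic phase retrieval via PhaseLift. arXiv:1508.00522.
\bibitem{KM} C.~K\"ummerle and D.~G. Mixon. Explicit restricted isometries with $k=m^{2/3-o(1)}$. arXiv:2611.14475.
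\bibitem{RRV} R.~Raz, O.~Reingold, and S.~Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. System Sci.}, 65, 2002.
\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12, 2012.
\bibitem{Zahl} J.~Zahl. Sphere tangencies, line incidences and Lie's line-sphere correspondence. \emph{Math. Proc. Cambridge Philos. Soc.}, 172, 2022.
\end{thebibliography}
\end{document}
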